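# Near-Optimal Parallel Sampling of the Critical Planar Ising Model via Random Screening on Tessellated Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, the number of parallel rounds that a masked diffusion sampler needs for the critical Ising model on a two-dimensional torus with $n$ sites. In each round such a sampler draws a batch of spins independently from their conditional distributions given the earlier batches. We show that, on a large torus, the smallest Kullback–Leibler error attainable in $T$ rounds is $nT^{-9}$ up to powers of $\log T$. A fixed error therefore requires $n^{1/9+o(1)}$ rounds. The lower bound holds for all deterministic rules that adapt to the sampled values, and it also bounds the depth of any directed acyclic graph approximating the field. The upper bound is attained by a fixed schedule on colored tessellations. Both rest on a screening property: once a random fraction $p$ of the spins is observed, conditional covariances decay exponentially beyond distance $p^{-4/7}$.

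## 1 Introduction

Generative models for images and other large discrete arrays often fill in many entries at once. Masked diffusion models (Austin et al., 2021; Chang et al., 2022) choose a batch of empty sites, predict each one from the sites already filled, and sample the batch independently. Dependence within a batch is lost even when every prediction is exact, so fewer rounds come at the price of a biased output. This is of particular concern for fields with dependence at all scales. The critical planar Ising model is the standard example, and critical lattice fields are themselves an active target of generative samplers (Singha et al., 2026).

One line of work chooses the sites uniformly at random and optimizes the batch sizes (Chen et al., 2025; Lavenant and Zanella, 2025). For the Ising model on $n$ sites, the resulting Kullback–Leibler (KL) error after $T$ rounds is of order $n/T$. Other schedules exploit geometry by keeping the sites of a batch far apart (Besnier et al., 2025), with guarantees available under exponential conditional mixing (Sheriff, 2026). That assumption fails at criticality. One can still sample separators recursively, as in nested dissection (George, 1973), which is exact and takes $O(\sqrt n)$ rounds.

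Wen et al. (2026a) define the *serial depth* of a distribution as the fewest rounds in which any deterministic adaptive rule meets a given error budget. They find it for Markov chains and several combinatorial families. Wen et al. (2026b), who also review work on Gaussian lattice fields, obtain polynomial depths for broadcast trees. For binary trees their lower bound covers the regime below the reconstruction threshold, where sampled values say little about large scales. The critical Ising model is in the opposite regime, since a vanishing fraction of its spins already reveals the large-scale magnetization. To our knowledge, neither a polynomial lower bound nor an upper bound below $\sqrt n$ was available for it.

Our contribution is to show that its serial depth is $n^{1/9}$ up to logarithmic factors. The error of the best schedule falls as $T^{-9}$ rather than $T^{-1}$, but no rule removes the polynomial slowing down. The exponent has a simple reading. A box of side $r$ is screened from its surroundings once about $r^{1/4}$ scattered spins in it are known. With $T$ rounds these can be drawn one at a time only if $r\lesssim T^4$. Each of the $n/T^8$ boxes of that size then contributes an error of order $1/T$.

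Our schedule shares with that of Wen et al. (2026b) the principle of sampling sparse sites before dense ones. Our screening bound resembles the result of Ding et al. (2023), who find the correlation length $h^{-8/7}$ for the critical model in an independent Gaussian field of strength $h$. Here the perturbation consists of infinite fields at sparse sites, with signs drawn from the critical model itself, and we give a separate proof. The main further difficulty is the lower bound, which must allow for sites placed adaptively in any geometry.

Section 2 defines the samplers and states the main result. Section 3 collects properties of conditional covariances, including screening. Section 4 constructs the schedule, and Section 5 proves the matching lower bound. A discussion follows. The Appendix proves the properties stated in Section 3.

## 2 Parallel sampling on ordered partitions

Let $\Lambda=(\mathbb Z/L\mathbb Z)^2$ with $L\ge3$ and $n=L^2$. Write $|x-y|$ for the $\ell_\infty$ distance, $B(z,r)=\{x:|x-z|\le r\}$ and $\partial B(z,r)=\{x:|x-z|=r\}$. The critical Ising model is
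$$
\mu(\sigma)\propto\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y\Big),\qquad \sigma\in\{\pm1\}^\Lambda,\qquad \beta=\tfrac12\log(1+\sqrt2), \tag{1}
$$
where the sum is over nearest-neighbor edges. A *pinned measure* $\nu$ is $\mu$ conditioned on the values of some spins, called its *pins*. We abbreviate $\mathrm{Cov}_\nu(\sigma_x,\sigma_y)$ to $\mathrm{Cov}_\nu(x,y)$, and $\mathrm{Cov}_\nu(f,\sigma_y)$ to $\mathrm{Cov}_\nu(f,y)$. The letters $c,C$ denote positive absolute constants that may change from line to line.

A *rule* splits $\Lambda$ into nonempty batches $S_1,\dots,S_\tau$, choosing $S_t$ as a deterministic function of the spins in the earlier batches. The spins in $S_t$ are drawn independently, each from its conditional distribution under $\mu$ given the earlier batches. A *fixed schedule* is a rule that ignores the sampled values. We write $q$ for the law of the output and take all expectations with $\sigma\sim\mu$. The serial depth $D_\varepsilon$ is the minimum of $E\tau$ over rules with $KL(\mu\|q)\le\varepsilon$.

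Conditioning on the state reached by a rule is the same as pinning the spins it has revealed. The chain rule therefore gives (Ben-Hamu et al., 2025; Wen et al., 2026a)
$$
KL(\mu\|q)=E\sum_{t\le\tau}\Big\{\sum_{x\in S_t}H_t(\sigma_x)-H_t(\sigma_{S_t})\Big\}, \tag{2}
$$
where $H_t$ is entropy under $\mu$ pinned on the earlier batches.

We rewrite (2) in terms of pairs. Order each batch, possibly using independent randomness, and let $\pi_y$ be $\mu$ pinned at all sites that precede $y$. By two more applications of the chain rule, (2) is the expected sum of the mutual informations $I_{\pi_y}(\sigma_x;\sigma_y)$ over pairs in which $x$ follows $y$ in the same batch. An unpinned spin takes each value with probability at least $c$, because it has only four neighbors. Pinsker's inequality and the $\chi^2$ bound on KL divergence then make each mutual information comparable to a squared covariance. Hence
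$$
KL(\mu\|q)\asymp E\sum_{y}\ \sum_{x\text{ after }y\text{ in the same batch}}\mathrm{Cov}_{\pi_y}(x,y)^2, \tag{3}
$$
where $\asymp$ denotes equality up to absolute constant factors.

Our main result has two parts. **For every $L$ and every $T\ge3$, there is a fixed schedule with at most $T$ rounds such that**
$$
KL(\mu\|q)\le C\,n\,T^{-9}(\log T)^{16}. \tag{4}
$$
**Conversely, if $T\ge3$ and $L\ge CT^4(\log T)^{22}$, every rule with $E\tau\le T$ satisfies**
$$
KL(\mu\|q)\ge c\,n\,T^{-9}(\log T)^{-53}. \tag{5}
$$
For $n^{-1/9}\le\varepsilon\le1$ we have $(n/\varepsilon)^{4/9}\le L^{80/81}$. The size condition in (5) thus holds at the relevant $T$ for large $L$, and
$$
c\,(n/\varepsilon)^{1/9}(\log n)^{-6}\le D_\varepsilon\le C\,(n/\varepsilon)^{1/9}(\log n)^{2}. \tag{6}
$$

Replacing the exact conditional distributions by any others adds a nonnegative term to (2), so (5) also covers learned predictors. In particular, consider a Bayesian network on the spins, such as an approximation in the manner of Vecchia (1988). If its directed paths have at most $T$ nodes, its levels form a fixed schedule. Thus (5) applies whatever the parent sets and conditional tables.

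## 3 Conditional covariances of the critical field

### 3.1 Bounds under arbitrary pinning

Pinned measures are Markov, positively associated (FKG), and stochastically increasing in the pinned values. Let $\nu^{z}$ be obtained from $\nu$ by pinning a new site $z$ at a value drawn from $\nu$. Since $\sigma_z$ is binary, the law of total covariance reads
$$
E\,\mathrm{Cov}_{\nu^{z}}(f,g)=\mathrm{Cov}_\nu(f,g)-\frac{\mathrm{Cov}_\nu(f,z)\,\mathrm{Cov}_\nu(g,z)}{\mathrm{Var}_\nu(\sigma_z)},\qquad c\le\mathrm{Var}_\nu(\sigma_z)\le1. \tag{7}
$$
For increasing $f$ and $g$, the conditional covariance is therefore a nonnegative supermartingale as spins are revealed, even adaptively.

The following four properties are proved in Appendices A and B. Radii are positive integers, and "the same pins" means the same sites and values.

**(P1)** Let $r\le L/8$. If two pinned measures have the same pins in $B(z,2r-1)$, the probabilities they give to any configuration on $B(z,r)$ agree within a factor $C$.

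**(P2)** Let $r\le L/4$. If two pinned measures have the same pins in $B(x,r-1)$, their means of $\sigma_x$ differ by at most $Cr^{-1/8}$.

**(P3)** Every pinned measure satisfies $0\le\mathrm{Cov}_\nu(x,y)\le C(1+|x-y|)^{-1/4}$. This remains true after adding any external field.

**(P4)** If $r\le L/16$ and $x,y\in B(z,r)$, then $\mathrm{Cov}_\mu(x,y)\ge cr^{-1/4}$.

### 3.2 Screening by random observations

Give the sites independent rate-one exponential clocks, independent of $\sigma$. Let $A_p$ be the set of sites whose clock has rung by time $p$, and let $\nu_p$ be $\mu$ pinned on $A_p$ at the values of $\sigma$.

Consider $\chi(p)=\sum_yE\,\mathrm{Cov}_{\nu_p}(0,y)$. By translation invariance, $n\chi(p)=E\,\mathrm{Var}_{\nu_p}(M)$ with $M=\sum_x\sigma_x$. Each unpinned site is revealed at rate one, so (7) and Jensen's inequality give
$$
-n\chi'(p)\ge\sum_zE\,\mathrm{Cov}_{\nu_p}(M,z)^2\ge n\chi(p)^2,\qquad\text{hence}\qquad\chi(p)\le1/p. \tag{8}
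$$
This is a form of the pinning argument of Montanari (2008). Now let $0<p\le1$ and $\xi=p^{-4/7}$. We apply (P3) to both factors of the squared covariance when $|y|\le\xi$, and to one factor otherwise, to obtain
$$
G(p):=\sum_yE\,\mathrm{Cov}_{\nu_p}(0,y)^2\le C\big(\xi^{3/2}+\xi^{-1/4}/p\big)\le Cp^{-6/7}. \tag{9}
$$

The screening property strengthens (8) to exponential decay. In Appendix D we show that for all $L$, all $0<p\le1$ and all $x,y$,
$$
E\,\mathrm{Cov}_{\nu_p}(x,y)\le C\exp\big(-c\,p^{4/7}|x-y|\big). \tag{10}
$$
Summing over $y$ gives
$$
\sum_{y:\,|y-x|>\rho}E\,\mathrm{Cov}_{\nu_p}(x,y)\le Cp^{-8/7}\exp(-c\,p^{4/7}\rho). \tag{11}
$$

Below the screening length, random observations have little effect. Start from any pinned measure $\nu$, draw $\sigma\sim\nu$, and let $\tilde\nu$ be $\nu$ further pinned on $A_p\cap B(z,r)$, where $r\ge2$. Appendix C shows that
$$
E\,\mathrm{Cov}_{\tilde\nu}(x,y)^2\le C\big(\mathrm{Cov}_\nu(x,y)^2+r^{-20}\big)\exp\big(Cp\,r^{7/4}\log r\big). \tag{12}
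$$

## 4 Schedules based on colored tessellations

We prove (4) by building a schedule from the clocks of Section 3.2 and bounding its average error. Some realization of the clocks then does at least as well as the average. Empty batches are discarded. Let $m$ be a large integer, and put $\lambda=\log m$ and $p_0=(\lambda^2/m)^7<1$.

### 4.1 The sparse stage

Divide $[0,p_0]$ into $m$ equal intervals. The first $m$ batches consist of the sites whose clocks ring in these intervals, and we order each batch by its clocks. When a site rings, any other unpinned site rings in the same interval with conditional probability at most $p_0/m$. By (3) and (9), the average error of these rounds is at most
$$
C\,\frac{p_0}{m}\int_0^{p_0}nG(p)\,dp\le\frac{Cn\,p_0^{8/7}}{m}=Cn\,\lambda^{16}m^{-9}. \tag{13}
$$

### 4.2 The tessellated stages

There is one further stage for each $p=2^jp_0<1$, $j\ge0$. It reveals $A_{2p}\setminus A_p$, except that the last stage reveals all of $\Lambda\setminus A_p$. In either case, sites belong to the stage independently with probability at most $2p$.

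Let $\rho=\lceil K\lambda p^{-4/7}\rceil$, where $K\ge1$ is a large constant. Split each coordinate circle into an even number of intervals with lengths between $\rho$ and $2\rho$, or leave it whole if $L<2\rho$. Color the resulting tiles by the parities of their two indices. This is the four-coloring used for parallel block updates by Peruzzi et al. (2020). Distinct tiles of one color are more than $\rho$ apart.

Set $b=\lceil48p\rho^2\rceil$. For each color we use $b$ rounds. In each round we reveal one site of the stage from every tile of that color that still has one. A final round reveals any sites of the stage that are left over. The stage takes $4b+1\le C\lambda^2p^{-1/7}$ rounds, so all tessellated stages together take at most $C\lambda^2p_0^{-1/7}=Cm$.

The number of stage sites in a tile is binomial with mean at most $8p\rho^2\le b/6$. A given site is thus left over with probability at most $(e/6)^b\le m^{-10}$, since $b\ge48\lambda^2$. By (2), each leftover site adds at most $\log2$ to the error.

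In every other round of the stage, two sites $x,y$ of one batch satisfy $|x-y|>\rho$, and all of $A_p$ has already been revealed. Covariances lie in $[0,1]$, so (7) gives, conditionally on the clocks,
$$
E\,\mathrm{Cov}_{\pi_y}(x,y)^2\le E\,\mathrm{Cov}_{\pi_y}(x,y)\le E\,\mathrm{Cov}_{\nu_p}(x,y).
$$
By (3) and (11), these rounds have average error at most $Cnp^{-8/7}e^{-cK\lambda}\le Cnm^{8-cK}$. We choose $K$ so that this is at most $Cnm^{-10}$.

There are at most $C\lambda$ stages, so (13) dominates the total error. The schedule has at most $C'm$ rounds for an absolute constant $C'$. Taking $m=\lfloor T/C'\rfloor$ proves (4) for large $T$. For bounded $T$ a single batch suffices, as its error is at most $n\log2$.

## 5 Limits of adaptive schedules

We now prove (5). Revealing all spins must remove the covariance between two nearby block magnetizations. Some region must therefore supply a substantial amount of information about a block at a distance from it. By (P2) a single spin supplies very little, so the rule must reveal many informative spins together, and such spins are correlated. To keep the region close to the block, we add random pins that are used only in the analysis.

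Fix a rule with $E\tau\le T$. Set
$$
r=\lceil K_1T^4(\log T)^{20}\rceil,\qquad\lambda=\log r,\qquad p=r^{-7/4}/\lambda,\qquad\rho=\lceil K\lambda^{11/7}r\rceil.
$$
The constant $K\ge101$ is chosen first and $K_1$ afterwards, so $r$ may be assumed large. The size condition in (5) ensures $L\ge20\rho$.

### 5.1 Revealing a batch in continuous time

Use a second, independent family of exponential clocks to order the sites within each batch. At time $s\ge0$ of round $t$, let $W$ be the set of sites of $S_t$ whose clocks have not yet rung, with $W=\emptyset$ if $t>\tau$. Let $\pi$ be $\mu$ pinned at all sites revealed so far. Let $\hat\pi$ be $\pi$ further pinned on the auxiliary set $A_p$, which the rule does not see.

For a quantity $Y$ determined by the current state, write
$$
\langle Y\rangle=E\sum_{t\le\tau}\int_0^\infty Y_{t,s}\,ds .
$$
Sites of $W$ are revealed at rate one. Hence $\langle\mathbf 1_{y\in W}Y\rangle$ is the expectation of $Y$ just before $y$ is revealed, and (3) gives
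$$
KL(\mu\|q)\ge c\,\Big\langle\sum_{x,y\in W,\ x\ne y}\mathrm{Cov}_\pi(x,y)^2\Big\rangle. \tag{14}
$$
The measure $\hat\pi$ starts at $\nu_p$ and ends at a point mass. Summing (7) along the way yields
$$
E\,\mathrm{Cov}_{\nu_p}(f,g)=\Big\langle\sum_{y\in W\setminus A_p}\frac{\mathrm{Cov}_{\hat\pi}(f,y)\,\mathrm{Cov}_{\hat\pi}(g,y)}{\mathrm{Var}_{\hat\pi}(\sigma_y)}\Big\rangle. \tag{15}
$$

### 5.2 Locating an informative region

Take sites $z,z'$ with $|z-z'|=100r$, and define
$$
f=r^{-15/8}\sum_{x\in B(z,r)}\sigma_x,\qquad f'=r^{-15/8}\sum_{x\in B(z',r)}\sigma_x .
$$
By (P3), both have variance at most $C$ under every pinned measure. For $x\in B(z,r)$ and $x'\in B(z',r)$, equation (7), the Cauchy–Schwarz inequality, (P4) and (9) give
$$
E\,\mathrm{Cov}_{\nu_p}(x,x')\ge\mathrm{Cov}_\mu(x,x')-C\int_0^pG(s)\,ds\ge(c-C\lambda^{-1/7})\,r^{-1/4}.
$$
Thus $E\,\mathrm{Cov}_{\nu_p}(f,f')\ge c$ for large $r$.

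Put $a_y=\mathrm{Cov}_{\hat\pi}(f,y)$ and $a_y'=\mathrm{Cov}_{\hat\pi}(f',y)$. These lie in $[0,C]$ and vanish on $A_p$. By (15),
$$
\Big\langle\sum_{y\in W}a_ya'_y\Big\rangle\ge c,\qquad\Big\langle\sum_{y\in W}a_y^2\Big\rangle\le C,\qquad\Big\langle\sum_{y\in W}a_y'^2\Big\rangle\le C .
$$
Every site is at distance at least $50r$ from $z$ or from $z'$. Split the first sum accordingly and apply Cauchy–Schwarz to each part. After exchanging $z$ and $z'$ if necessary, we obtain
$$
\Big\langle\sum_{y\in W,\ |y-z|\ge50r}a_y^2\Big\rangle\ge c. \tag{16}
$$

Distant sites contribute little to (16). Given the clocks, the next site to be revealed is determined by the spins revealed so far. Optional stopping for the supermartingale $a_y$ therefore gives $\langle\mathbf 1_{y\in W}a_y\rangle\le E\,\mathrm{Cov}_{\nu_p}(f,y)$. Since $p^{4/7}\rho\ge K\lambda$, it follows from (11) that
$$
\Big\langle\sum_{y\in W,\ |y-z|>\rho}a_y^2\Big\rangle\le Cr^{1/8}p^{-8/7}e^{-cK\lambda}\le C/r
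$$
when $K$ is large enough. The remaining sites in (16) are covered by at most $C(\rho/r)^2\le C\lambda^4$ boxes of radius $r$. Consequently there is a deterministic site $u$, with $49r\le|u-z|\le\rho+r$, such that
$$
\langle Y\rangle\ge c\lambda^{-4},\qquad\text{where }Y=\sum_{y\in W_u}a_y^2\ \text{ and }\ W_u=W\cap B(u,r). \tag{17}
$$

### 5.3 Converting information into error

Let $Z_u=\sum_{x,y\in W_u,\,x\ne y}\mathrm{Cov}_\pi(x,y)^2$. We show that, conditionally on the history of the rule and averaging over the auxiliary pins,
$$
E[\,Y\mid\text{history}\,]\le Cr^{-1/4}+CZ_u^{1/2}. \tag{18}
$$

Let $\tilde\pi$ be $\pi$ further pinned only on $A_p\cap B(u,4r)$. For $y\in W_u$, let $\varphi_y$ be the conditional mean of $\sigma_y$ given the spins on $\partial B(u,2r)$. This is the same increasing function under $\hat\pi$ and under $\tilde\pi$. The function $f$ depends only on spins outside $B(u,2r)$, so the Markov property gives $a_y=\mathrm{Cov}_{\hat\pi}(f,\varphi_y)$. For a unit vector $h$ indexed by $W_u$, Cauchy–Schwarz and (P1) yield
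$$
\Big(\sum_yh_ya_y\Big)^2\le C\,\mathrm{Var}_{\hat\pi}\Big(\sum_yh_y\varphi_y\Big)\le C\,\mathrm{Var}_{\tilde\pi}\Big(\sum_yh_y\varphi_y\Big).
$$
Hence $Y$ is at most $C$ times the operator norm of the matrix $\Gamma_{xy}=\mathrm{Cov}_{\tilde\pi}(\varphi_x,\varphi_y)$.

The diagonal entries of $\Gamma$ are at most $Cr^{-1/4}$ by (P2). Positive association and the law of total covariance give $0\le\Gamma_{xy}\le\mathrm{Cov}_{\tilde\pi}(x,y)$. Bounding the off-diagonal part by its Frobenius norm, we find
$$
Y\le Cr^{-1/4}+C\Big(\sum_{x,y\in W_u,\ x\ne y}\mathrm{Cov}_{\tilde\pi}(x,y)^2\Big)^{1/2}.
$$
Given the history, $\sigma$ has law $\pi$ and $A_p$ is independent of it. We may therefore apply (12) with radius $4r$, and the exponential factor there is bounded by our choice of $p$. There are at most $Cr^4$ pairs, so Jensen's inequality proves (18).

It remains to integrate over time. Each site belongs to exactly one batch and $Y\le C|W_u|$. Times $s>3\lambda$ thus contribute at most $Cr^2e^{-3\lambda}=C/r$ to $\langle Y\rangle$. The other times have total mass $\langle\mathbf 1_{s\le3\lambda}\rangle\le3\lambda T$. Combining (17), (18) and Cauchy–Schwarz,
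$$
c\lambda^{-4}\le C/r+C\lambda Tr^{-1/4}+C\big(\lambda T\langle Z_u\rangle\big)^{1/2}.
$$
We have $\lambda^5Tr^{-1/4}\le C(\log K_1)^5K_1^{-1/4}$. For large $K_1$ the first two terms on the right are therefore at most half of the left side, and
$$
\langle Z_u\rangle\ge c\,\lambda^{-9}/T .
$$

Repeat the argument for at least $cn/\rho^2$ initial sites $z$ that are at least $10\rho$ apart. Each resulting box $B(u,r)$ lies within $3\rho$ of its initial site, so the boxes are disjoint. Their contributions add in (14), giving
$$
KL(\mu\|q)\ge\frac{c\,n}{\rho^2\lambda^9T}\ge c\,n\,T^{-9}(\log T)^{-53}.
$$
This proves (5).

## 6 Discussion

We have found the optimal trade-off between rounds and error for the critical planar Ising model, up to logarithmic factors that we have not tried to optimize.

Two comparisons put the exponent in context. Unpinned neighbors always have covariance at least $c$, by (7). A uniformly random order therefore has average error at least $c(n/T-1)$ by (3), whatever its fixed batch sizes. On the other hand, above the critical temperature the bound in (P2) becomes exponential in $r$ (Ding, Song and Sun, 2023). A single colored tessellation with tiles of side $O(\log n)$ then attains a fixed error in $O(\log^2n)$ rounds. Polynomial depth thus appears only on reaching the critical point from high temperatures.

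The results concern the torus and forward KL divergence. The upper bound counts rounds and does not address the cost of evaluating the conditional distributions. For randomized rules, (5) bounds the divergence averaged over the seed when every seed uses at most $T$ rounds, but it does not bound the divergence of the mixture. Samplers that verify and revise their draws (Anari et al., 2024) are also outside its scope.

For a critical field in dimension $d$ with correlations of order $|x|^{-2\Delta}$, the count in Section 1 suggests the depth exponent $2\Delta/(d+2\Delta)$. We have proved only the planar Ising case $d=2$, $\Delta=1/8$. Our proof of (10) uses planar circuits, so other dimensions will need a different argument.

# Appendix

## A Bounds under arbitrary pinning

We use three published results.

1. **Boundary influence** (Ding, Song and Sun, 2023, Theorem 1.1). Take a ferromagnetic Ising model on a finite graph, a vertex set $O$, and a vertex $o\notin O$. Over all external fields with values in $[-\infty,\infty]$ off $O$, the difference between the means of $\sigma_o$ under all-plus and all-minus values on $O$ is largest at zero field.
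2. **Critical exponents** (Wu, 1966; Duminil-Copin et al., 2011). The critical model on $\mathbb Z^2$ has a unique Gibbs measure $\mu_\infty$, and $\mathrm{Cov}_{\mu_\infty}(x,y)\ge c|x-y|^{-1/4}$ for $x\ne y$. With plus spins on $\partial B(x,r)$, the mean of $\sigma_x$ is at most $Cr^{-1/8}$.
3. **Annulus crossings** (Duminil-Copin et al., 2011). Put plus spins on $\partial B(z,2r)$ and constrain the spins on $\partial B(z,r)$ to be equal. Their common mean is at most $1-c$. Indeed, it is the probability of a random-cluster crossing of the annulus, and a dual circuit has probability at least $c$ under any boundary condition.

**Proof of (P2) and (P3).** Pins are infinite fields. By monotonicity, both means in (P2) lie between those obtained from all-minus and all-plus values on $\partial B(x,r)$. The first two results bound that gap by $Cr^{-1/8}$, also in the presence of a further field.

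For (P3), assume $|x-y|\ge3$ and take $r=\lfloor|x-y|/3\rfloor$. Given the spins outside $B(x,r-1)\cup B(y,r-1)$, the two spins are independent. Each conditional mean ranges over an interval of length at most $Cr^{-1/8}$, so the covariance is at most $Cr^{-1/4}$. It is nonnegative by FKG.

**Proof of (P1).** Let $Z(\eta,\zeta)$ be the partition function of the region between $\partial B(z,r)$ and $\partial B(z,2r)$, with its interior pins and with boundary values $\eta$ and $\zeta$, respectively. For $\eta\ge\eta'$, the ratio $Z(\eta,\zeta)/Z(\eta',\zeta)$ is the mean of an increasing function, and so increases with $\zeta$. Therefore
$$
1\le\frac{Z(\eta,\zeta)\,Z(-,-)}{Z(\eta,-)\,Z(-,\zeta)}\le\kappa:=\frac{Z(+,+)\,Z(-,-)}{Z(+,-)\,Z(-,+)} .
$$
Contract $\partial B(z,r)$ to one vertex $o$. Choose the field at $o$ so that its means under the two constant outer boundary conditions are opposite. They then equal $\pm\tanh(\frac14\log\kappa)$. The first and third results give $\tanh(\frac14\log\kappa)\le1-c$, so $\kappa\le C$.

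Thus $Z$ is within a constant factor of a product of a function of $\eta$ and a function of $\zeta$. The marginal on $B(z,r)$ is then within a constant factor of a distribution determined by the pins in $B(z,2r-1)$ alone. This proves (P1). The same argument compares $\mu$ with $\mu_\infty$ on $B(z,r)$.

## B Two-replica percolation

We use the representation of Chayes et al. (1998); see also Aizenman et al. (2020). Draw $\sigma,\sigma'$ independently from a pinned measure $\nu$, and mark the edges independently with probability $1-e^{-4\beta}$. Write $P_\nu$ for the joint law. A site is *open* if $\sigma_x=1$ and $\sigma'_x=-1$. An edge is open if it is marked and both its ends are open. We write $x\leftrightarrow y$ when a path of open sites and edges joins $x$ to $y$.

An event is *increasing* if it increases in $\sigma$, in $-\sigma'$ and in the marks. Increasing events are positively correlated, because $P_\nu$ is a product of positively associated measures.

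**Covariances as connections.** Put $d=(\sigma-\sigma')/2$. Given $\sigma+\sigma'$, the nonzero values of $d$ form a zero-field Ising model with coupling $2\beta$. The marked edges joining equal nonzero values form its Edwards–Sokal configuration. Since $\mathrm{Cov}_\nu(x,y)=2E[d_xd_y]$ and the two signs are symmetric,
$$
\mathrm{Cov}_\nu(x,y)=4P_\nu(x\leftrightarrow y). \tag{19}
$$

**Arms.** Suppose there are no pins, and condition both replicas outside $B(x,r-1)$. The probability of $x\leftrightarrow\partial B(x,r)$ is largest when $\sigma=1$ and $\sigma'=-1$ on $\partial B(x,r)$. In that case it equals $E\,d_x\le Cr^{-1/8}$, by the same representation. This bound is uniform in $L$, so letting $L\to\infty$ extends (19) to $\mu_\infty$.

Now work under $P=P_{\mu_\infty}$ and take $|x-y|=3r$. A connection from $x$ to $y$ contains an arm around each endpoint, so
$$
cr^{-1/4}\le P(x\leftrightarrow y)\le Cr^{-1/8}\,P\big(x\leftrightarrow\partial B(x,r)\big).
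$$
Hence $P(x\leftrightarrow\partial B(x,r))\ge cr^{-1/8}$. Apply this at radius $3r$, and bound the part of the arm inside radius $r$ from above. We obtain $P(\partial B(x,r)\leftrightarrow\partial B(x,3r))\ge c$. By symmetry, a $2r\times6r$ rectangle is then crossed in the short direction with probability at least $c$.

**Circuits.** Köhler-Schindler and Tassion (2023, Theorem 1) prove the following for every positively associated bond percolation invariant under the symmetries of $\mathbb Z^2$. For each aspect ratio there is an increasing homeomorphism $\psi$ of $[0,1]$, independent of the scale, such that the probability of a long crossing is at least $\psi$ of the probability of a short crossing. Applying this to $P$ and intersecting four long crossings, we find that an open circuit surrounds $z$ in $B(z,2r)\setminus B(z,r)$ with probability at least $c$. For bounded $r$ this is immediate.

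Let $\mathcal O$ be this circuit event, and let $N$ count the sites of $B(z,r)$ connected to $\partial B(z,2r)$. On $\mathcal O$ all these sites are connected to the circuit. Positive association gives $E[N\mathbf 1_{\mathcal O}]\ge cr^{15/8}$, while (19) and (P3) give
$$
E[N^2\mathbf 1_{\mathcal O}]\le\sum_{x,y\in B(z,r)}P(x\leftrightarrow y)\le Cr^{15/4}.
$$
We apply the Paley–Zygmund inequality and transfer the result to the torus by Appendix A. There is thus $c_0>0$ such that, for $r\le L/16$,
$$
P_\mu\big(\mathcal E(z,r)\big)\ge c_0,\qquad\text{where }\ \mathcal E(z,r)=\mathcal O\cap\{N\ge c_0r^{15/8}\}. \tag{20}
$$
This event is increasing and depends only on $B(z,2r)$.

**Proof of (P4).** The event $\mathcal O$, together with arms from $x$ and $y$ to $\partial B(z,2r)$, connects $x$ to $y$. Under $P$ this intersection has probability at least $cr^{-1/4}$. It depends only on $B(z,2r)$, so the bound transfers to $P_\mu$, and (19) gives (P4).

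## C Stability under sparse pinning

Start from a pinned measure and reveal the sites of $V=B(z,r)$ at rate one. Fix an increasing event $\mathcal E$, and let $X_p$ be its two-replica probability under the pinned measure reached at time $p$. We prove (12) together with
$$
E(X_p-X_0)^2\le Cp\,r^{7/4}. \tag{21}
$$

Let $\nu$ be the current measure and $X=P_\nu(\mathcal E)$. If $X=0$ it remains zero, so assume $X>0$. For unpinned $w\in V$, let $m_w$ and $v_w$ be the mean and variance of $\sigma_w$. Define, with expectations under $P_\nu$,
$$
\alpha_w=E[\mathbf 1_{\mathcal E}(\sigma_w-m_w)],\quad\alpha'_w=E[\mathbf 1_{\mathcal E}(\sigma'_w-m_w)],\quad\gamma_w=E[\mathbf 1_{\mathcal E}(\sigma_w-m_w)(\sigma'_w-m_w)].
$$
Pinning $\sigma_w=s$ multiplies $\nu$ by $1+(s-m_w)(\sigma_w-m_w)/v_w$. It therefore changes $X$ by
$$
J_w=\frac{s-m_w}{v_w}(\alpha_w+\alpha'_w)+\frac{(s-m_w)^2}{v_w^2}\,\gamma_w ,
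$$
whose mean over $s$ is $\gamma_w/v_w$.

**Size of the jumps.** Put $g(s,s')=P_\nu(\mathcal E\mid\sigma_w=s,\sigma'_w=s')$. The two differences $g(1,s')-g(-1,s')$ are nonnegative. The number $\alpha_w$ is a combination of them with coefficients at least $c$, and $\gamma_w$ is a combination with bounded coefficients. Hence $|\gamma_w|\le C\alpha_w$, and $J_w^2\le C(\alpha_w^2+\alpha_w'^2)$.

We bound $\|\alpha\|$ by the usual proof of the level-one inequality (see Talagrand, 1996). By (P3), the covariance matrix on $V$ has norm at most $\Sigma=Cr^{7/4}$ under any external field. It follows that
$$
\log E\exp\Big(\sum_wh_w(\sigma_w-m_w)\Big)\le\Sigma\|h\|^2/2 .
$$
Jensen's inequality conditionally on $\mathcal E$ gives $h\cdot\alpha/X\le\log(1/X)+\Sigma\|h\|^2/2$. Taking $h=\alpha/(\Sigma X)$ yields $\|\alpha\|^2\le2\Sigma X^2\log(1/X)$, and the same holds for $\alpha'$. Therefore
$$
\sum_wJ_w^2\le Cr^{7/4}X^2\log(1/X). \tag{22}
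$$

**Proof of (21).** The drift of $X$ is $\sum_w\gamma_w/v_w$. By Cauchy–Schwarz, independence of the replicas and (P3), its absolute value is at most
$$
C\Big(\sum_{w,w'\in V}\mathrm{Cov}_\nu(w,w')^2\Big)^{1/2}\le Cr^{7/4}.
$$
Together with (22), this gives $\frac{d}{dp}E(X_p-X_0)^2\le Cr^{7/4}$.

**Proof of (12).** Take $\mathcal E=\{x\leftrightarrow y\}$. The drift is now nonpositive, by (19) and (7). Moreover, $X^2\log(1/X)\le10(\log r)(X^2+r^{-20})$ for $r\ge2$. Thus (22) gives
$$
\frac{d}{dp}EX_p^2\le Cr^{7/4}(\log r)\big(EX_p^2+r^{-20}\big).
$$
Gronwall's inequality and (19) complete the proof.

## D Exponential screening

We prove (10) in three steps. A long open path typically collects many sites, which by (8) makes crossings unlikely at some scale comparable to $p^{-4/7}$. A coarse-graining argument then gives exponential decay. The comparison of a lower and an upper bound on the volume of disagreement follows the approach used for random fields by Aizenman and Wehr (1990) and Aizenman et al. (2020).

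Let $\delta>0$ be a small constant. Expected covariances decrease with $p$, so we may assume $p\le\delta$. Put $\ell=\lfloor(\delta/p)^{4/7}\rfloor$, so that $\delta/4\le p\ell^{7/4}\le\delta$. All local events below have radius at most a constant multiple of $\ell$. We may assume that $L$ is a sufficiently large multiple of these radii, since otherwise (10) holds by enlarging $C$.

**Chains.** For each $r$, fix a maximal set $\mathcal N_r$ of sites at mutual distances greater than $r$. Every site is within $r$ of $\mathcal N_r$, and a box of radius $42r$ contains at most $M_0=85^2$ of its points. An *$r$-chain* is a sequence $z_1,\dots,z_k$ in $\mathcal N_r$ with $|z_{i+1}-z_i|\le42r$ and $|z_i-z_j|>39r$ for $i\ne j$. At most $M_0^k$ chains of length $k$ start within $r$ of a given site.

If a path joins $x$ to $y$ and $|x-y|\ge42kr$, then it meets every box $B(z_i,r)$ of some $r$-chain of length $k$ with $|z_1-x|\le r$. Indeed, given $z_i$, choose $z_{i+1}$ within $r$ of the site that follows the last visit of the path to $B(z_i,40r)$. All the $z_i$ lie within $42kr$ of $x$ and more than $40r$ from $y$.

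**Step 1: most boxes contain large clusters.** Let $\nu^{[z]}$ be $\mu$ pinned only on $A_p\cap B(z,4\ell-1)$. Call $z$ *good* if $P_{\nu^{[z]}}(\mathcal E(z,\ell))\ge c_1$, for a constant $c_1$ chosen next.

Condition on all spins and clocks outside $B(z,4\ell-1)$. By (20) and (P1), the resulting pinned measure gives $\mathcal E(z,\ell)$ a probability $X_0\ge c$. By (21) and Chebyshev's inequality, adding the pins inside the box leaves this probability at least $X_0/2$, except with probability $C\delta$. Using (P1) once more, we can choose $c_1$ independently of $\delta$ so that $z$ is bad with conditional probability at most $C\delta$. Also by (P1), a good $z$ satisfies
$$
P_{\nu_p}\big(\mathcal E(z,\ell)\big)\ge c. \tag{23}
$$

The boxes $B(z_i,4\ell)$ of an $\ell$-chain are disjoint. A given chain of length $k$ thus has at least $k/2$ bad points with probability at most $2^k(C\delta)^{k/2}$. We fix $\delta$ so that this is at most $(eM_0)^{-k}$.

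**Step 2: crossings are unlikely at some scale.** For $R=42k\ell$, let
$$
\mathcal F_z=\{B(z,R)\leftrightarrow\partial B(z,5R)\},\qquad\theta(R)=E\,P_{\nu_p}(\mathcal F_0).
$$
Except with probability $Ck^2e^{-k}$, every $\ell$-chain of length $k$ starting in $B(0,6R)$ has at least $k/2$ good points. Fix pins with this property.

Apply the chain construction from both ends of a path realizing $\mathcal F_0$. This gives at least $k^2/4$ pairs of good points $z,z'\in\mathcal N_\ell$ with $|z|\le2R$, $4R\le|z'|\le6R$ and $B(z,\ell)\leftrightarrow B(z',\ell)$. Summing over all good pairs in these ranges,
$$
\frac{k^2}{4}\,P_{\nu_p}(\mathcal F_0)\le\sum_{z,z'}P_{\nu_p}\big(B(z,\ell)\leftrightarrow B(z',\ell)\big).
$$
If such a connection occurs together with $\mathcal E(z,\ell)$ and $\mathcal E(z',\ell)$, the connecting path meets both circuits. At least $c_0^2\ell^{15/4}$ pairs of sites of the two boxes are then connected. Positive association and (23) give
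$$
c\,\ell^{15/4}P_{\nu_p}\big(B(z,\ell)\leftrightarrow B(z',\ell)\big)\le\sum_{x\in B(z,\ell),\ y\in B(z',\ell)}P_{\nu_p}(x\leftrightarrow y).
$$

Each pair $(x,y)$ appears for boundedly many $(z,z')$, and satisfies $|x|\le3R$ and $R\le|x-y|\le9R$. Average over the pins, and use (19), translation invariance and $R/k=42\ell$. We obtain
$$
\theta(R)\le Ck^2e^{-k}+C\ell^{-7/4}\sum_{R\le|y|\le9R}E\,\mathrm{Cov}_{\nu_p}(0,y).
$$
Now sum over $k=2,4,\dots,2^J$. Each $y$ is counted at most four times, so by (8) the sum is at most $C+C/(p\ell^{7/4})\le C_1$, with $C_1$ independent of $J$. For any $\delta'>0$, taking $J=\lceil C_1/\delta'\rceil$ gives a scale $R\le42\cdot2^J\ell$ with $\theta(R)\le\delta'$.

**Step 3: iteration.** Let $\theta_z$ be the two-replica probability of $\mathcal F_z$ under $\mu$ pinned only on $A_p\cap B(z,10R-1)$. We apply (P1) three times.

- We have $\theta_z\le CP_{\nu_p}(\mathcal F_z)$, so $E\theta_z\le C\delta'$.
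- Under $P_{\nu_p}$, the probability of $\mathcal F_z$ given everything outside $B(z,10R-1)$ is at most $C\theta_z$.
- The mean of $\theta_z$ given all spins and clocks outside $B(z,20R-1)$ is at most $C\,E\theta_z$.

The points of an $R$-chain are more than $39R$ apart. Conditioning successively, first on the replicas and then on the pins, we get
$$
E\,P_{\nu_p}\Big(\bigcap_{i\le k}\mathcal F_{z_i}\Big)\le E\prod_{i\le k}C\theta_{z_i}\le(C_2\delta')^k,
$$
where $C_2$ does not depend on $\delta'$. Choose $\delta'=1/(eM_0C_2)$.

If $x\leftrightarrow y$, all the events $\mathcal F_{z_i}$ occur along some $R$-chain of length $k=\lfloor|x-y|/(42R)\rfloor$ that starts within $R$ of $x$. A union bound gives $E\,P_{\nu_p}(x\leftrightarrow y)\le e^{-k}$. Since $R\le Cp^{-4/7}$, equation (19) yields (10).

## References

Aizenman, M., Harel, M., and Peled, R. (2020). Exponential decay of correlations in the 2D random field Ising model. *Journal of Statistical Physics*, 180:304–331.

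Aizenman, M. and Wehr, J. (1990). Rounding effects of quenched randomness on first-order phase transitions. *Communications in Mathematical Physics*, 130:489–528.

Anari, N., Gao, R., and Rubinstein, A. (2024). Parallel sampling via counting. *ACM Symposium on Theory of Computing*.

Austin, J., Johnson, D. D., Ho, J., Tarlow, D., and van den Berg, R. (2021). Structured denoising diffusion models in discrete state-spaces. *Advances in Neural Information Processing Systems*, 34.

Ben-Hamu, H., Gat, I., Severo, D., Nolte, N., and Karrer, B. (2025). Accelerated sampling from masked diffusion models via entropy bounded unmasking. arXiv:2505.24857.

Besnier, V., Chen, M., Hurych, D., Valle, E., and Cord, M. (2025). Halton scheduler for masked generative image transformer. *International Conference on Learning Representations*.

Chang, H., Zhang, H., Jiang, L., Liu, C., and Freeman, W. T. (2022). MaskGIT: Masked generative image transformer. *IEEE/CVF Conference on Computer Vision and Pattern Recognition*.

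Chayes, L., Machta, J., and Redner, O. (1998). Graphical representations for Ising systems in external fields. *Journal of Statistical Physics*, 93:17–32.

Chen, S., Cong, K., and Li, J. (2025). Optimal inference schedules for masked diffusion models. arXiv:2511.04647.

Ding, J., Huang, F., and Xia, A. (2023). A phase transition and critical phenomenon for the two-dimensional random field Ising model. arXiv:2310.12141. Cited as Ding et al. (2023).

Ding, J., Song, J., and Sun, R. (2023). A new correlation inequality for Ising models with external fields. *Probability Theory and Related Fields*, 186:477–492.

Duminil-Copin, H., Hongler, C., and Nolin, P. (2011). Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model. *Communications on Pure and Applied Mathematics*, 64:1165–1198.

George, A. (1973). Nested dissection of a regular finite element mesh. *SIAM Journal on Numerical Analysis*, 10:345–363.

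Köhler-Schindler, L. and Tassion, V. (2023). Crossing probabilities for planar percolation. *Duke Mathematical Journal*, 172:809–838.

Lavenant, H. and Zanella, G. (2025). Error bounds and optimal schedules for masked diffusions with factorized approximations. arXiv:2510.25544.

Montanari, A. (2008). Estimating random variables from random sparse observations. *European Transactions on Telecommunications*, 19:385–403.

Peruzzi, M., Banerjee, S., and Finley, A. O. (2020). Highly scalable Bayesian geostatistical modeling via meshed Gaussian processes on partitioned domains. arXiv:2003.11208.

Sheriff, F. (2026). End-to-end guarantees for masked diffusion models under conditional mixing. arXiv:2610.39444.

Singha, A., Kauffmann, J., Cellini, E., Jansen, K., and Nakajima, S. (2026). Scalable generative sampling and multilevel estimation for lattice field theories near criticality. arXiv:2604.10209.

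Talagrand, M. (1996). How much are increasing sets positively correlated? *Combinatorica*, 16:243–258.

Vecchia, A. V. (1988). Estimation and model identification for continuous spatial processes. *Journal of the Royal Statistical Society, Series B*, 50:297–312.

Wen, C., Liang, W., Lu, J., and Lin, Z. (2026a). Serial depth of adaptive parallel sampling: Lower bounds and schedules for masked diffusion models. arXiv:2608.25505.

Wen, C., Liang, W., and Lu, J. (2026b). The price of not planning: Parallel sampling depth peaks at the reconstruction threshold. arXiv:2611.21285.

Wu, T. T. (1966). Theory of Toeplitz determinants and the spin correlations of the two-dimensional Ising model. I. *Physical Review*, 149:380–401.
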